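# Full regularity of optimal thermal insulators in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that planar minimizers of the Caffarelli–Kriventsov thermal insulation problem have no singular points. Their free boundary is a locally finite union of real-analytic arcs, which meet tangentially at isolated branch points. The absence of singular points holds for vector-valued almost minimizers of general Robin-type energies. It therefore also applies to optimal Robin partitions and to minimizers of sums of Robin eigenvalues.

## 1. Introduction

For a function $u$ of class $SBV$, with jump set $J_u$ and traces $u^\pm$, put
$$F(u;B)=\int_B|\nabla u|^2+\int_{J_u\cap B}\big(\theta(u^+)+\theta(u^-)\big)\,d\mathcal H^1 .$$
The planar thermal insulation problem is to minimize $F(u;\mathbb R^2)+C_0|\{u>0\}|$, with $\theta(t)=t^2$ and $C_0>0$, among functions equal to $1$ on a given body $\Omega$. The insulator is $\{u>0\}$. It may touch itself and enclose cavities.

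### Previous results

- Caffarelli and Kriventsov [CK], and Bucur and Luckhaus [BL], proved that minimizers exist and take values in $\{0\}\cup[\delta,1]$.
- Kriventsov [Kr] proved that near a flat point the free boundary is a union of two $C^{1,\alpha}$ graphs. This applies at almost every free boundary point. He noted that whether $\overline{J_u}\setminus J_u$ is empty is open even in two dimensions.
- In the plane, [CK] proved flatness at boundary points of individual cavities. They left open whether non-flat points occur where cavities accumulate.
- The best general result I know is due to Labourie and Milakis [LM]: $\nabla u\in L^{2+\varepsilon}_{\rm loc}$, and the singular set has dimension less than $n-1$. They suggest that in the plane it is empty and $\nabla u$ is locally bounded.

We settle these planar questions and determine the local structure of the free boundary.

### Results

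Let $X\subset\mathbb R^2$ be open. Let $\theta:\mathbb R^m\to[0,\infty)$ be locally Lipschitz and vanish exactly at $0$. Fix $\delta\in(0,1)$, $\Lambda\ge0$ and $s\in(0,\frac12]$. We call $u\in SBV_{\rm loc}(X;\mathbb R^m)$, of locally finite energy, an *almost minimizer* if:

**(H1)** $|u|\in\{0\}\cup[\delta,1/\delta]$ almost everywhere.

**(H2)** $F(u;\overline B_r)\le F(w;\overline B_r)+\Lambda r^{1+s}$ whenever $\overline B_r\subset X$, $r\le\delta$, and $w\in SBV_{\rm loc}$ satisfies $|w|\le2/\delta$ and $w=u$ outside $B_r$.

Let $K$ be the support of $\mathcal H^1\llcorner J_u$, and let $A=\{u\ne0\}\setminus K$.

**Theorem 1.** *Let $u$ be an almost minimizer, $x_0\in K$ and $B_{2d}(x_0)\subset X$. There are $\alpha,r_*,C>0$, depending only on $m,\theta,\delta,\Lambda,s,d$, with the following property. In suitable orthonormal coordinates, $A$ coincides in $B_{r_*}(x_0)$ with*
$$\{x_2>g_+(x_1)\}\qquad\text{or}\qquad\{x_2>g_+(x_1)\}\cup\{x_2<g_-(x_1)\},$$
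*where $g_-\le g_+$ and $\|g_\pm\|_{C^{1,\alpha}}\le C$. In this disk $K$ is the union of the graphs, and $u$ is Hölder continuous up to the boundary on each piece. Moreover $K=J_u$. In particular, $J_u$ is closed in $X$.*

An *optimal insulator* in $X$ is a scalar $u\ge0$ that satisfies (H1) and minimizes $F+C_0|\{u>0\}|$, with $\theta(t)=t^2$, under perturbations in disks. It is an almost minimizer. By [CK], every solution of the insulation problem is an optimal insulator in $\mathbb R^2\setminus\overline\Omega$.

A *branch point* is a point where the two graphs meet but do not coincide in any neighborhood.

**Theorem 2.** *Let $u$ be an optimal insulator.*

1. *The graphs are $C^{1,1}$, and $\nabla u\in L^\infty_{\rm loc}(X)$.*
2. *Branch points do not accumulate in $X$. On each side of a branch point, in tangent coordinates, the gap $g_+-g_-$ either vanishes identically or equals $(c+o(1))x_1^{2\ell}$, with $c>0$ and $\ell\ge1$ an integer.*
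3. *Away from the branch points, $K$ is a real-analytic curve.*

*In particular, only finitely many cavities meet any compact subset of $X$.*

Section 8 applies Theorem 1 to spectral problems. All results are interior and planar. The corresponding question for $n\ge3$ remains open.

### Method

We classify the blow-up limits, in the scaling of Bonnet [Bo] and [CK]. The idea of excluding a compact piece of the limit by translating it comes from Deangelis's solution of the Mumford–Shah conjecture [De] (see also [OA]). His theorem does not apply here, because the surface energy is different and a zero phase is present.

We use finite translations, as in Earnshaw's theorem in electrostatics, and need no prior regularity of the limit set. In particular, we do not use the flatness theorem of [Kr], which concerns scalar functions.

For Theorem 2 we combine Lewy's reflection by complex ODEs [Le] with a unique continuation argument. Branch points of planar Bernoulli problems have been studied by complex methods in [DSV, FSV]. For standard facts on $SBV$ and perimeter we refer to [AFP].

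## 2. Basic estimates

By (H1), $\mathcal H^1(J_u\cap B)\le CF(u;B)$. The following estimates are of standard type.

**Lemma 2.1.** *Let $B_{2r}(x)\subset X$, with $r$ small, and write $B_r=B_r(x)$.*

*(a) $F(u;\overline B_r)\le Cr$.*

*(b) If $K\cap B_r=\emptyset$, the harmonic replacement $h$ satisfies $\int_{B_r}|\nabla(u-h)|^2\le\Lambda r^{1+s}$. For $y,z\in B_{r/2}$,*
$$|u(y)-u(z)|^2\le C\frac{|y-z|}{r}\Big(\int_{B_r}|\nabla u|^2+r^{1+s}\Big).$$

*(c) If $x\in K$, then $\mathcal H^1(J_u\cap B_r)\ge cr$.*

*Proof.* For (a), compare with $u1_{X\setminus B_r}$. Part (b) is (H2) followed by the usual Campanato iteration.

For (c), take $x=0$ and put $e=F(u;B_r)$. Suppose that $\varepsilon:=\mathcal H^1(J_u\cap B_r)/r\le1/8$. By slicing and Fubini, there is $\rho\in(r/2,r)$ such that $u|_{\partial B_\rho}$ is in $H^1$, agrees with both traces, and satisfies
$$\int_{\partial B_\rho}|\partial_\tau u|^2\le Ce/r,\qquad \int_{J_u\cap B_\rho}(\rho-|y|)^{-1/2}d\mathcal H^1\le C\varepsilon\sqrt r .$$
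The harmonic extension $h$ then satisfies $|\nabla h(y)|^2\le Ce/(r(\rho-|y|))$.

Truncate each component of $u$ to its range on $\partial B_\rho$, and call the result $\bar u$. Its jumps are at most $C\sqrt e$. Integration by parts gives
$$\Big|\int_{B_\rho}\nabla h\cdot\nabla(\bar u-h)\Big|\le C\sqrt e\int_{J_u\cap B_\rho}|\nabla h|\le C\varepsilon e .$$
Comparing $u$ with $h$, we obtain
$$\Big(F(u;B_\rho)-\int_{B_\rho}|\nabla\bar u|^2\Big)+\int_{B_\rho}|\nabla(\bar u-h)|^2\le C\varepsilon e+\Lambda r^{1+s}.$$
The bracket is the mass of a nonnegative measure. Hence $\eta(r)=F(u;B_r)/r$ satisfies
$$\eta(\tau r)\le C(\tau+\varepsilon/\tau)\eta(r)+Cr^s/\tau\qquad(0<\tau\le1/4).$$

Suppose that $\varepsilon$ and $r$ are small enough. Since $\eta\le C$, one application makes $\eta$ small. Since $\varepsilon\le C\eta$ at every scale, iteration then gives $\eta(t)\to0$ as $t\to0$. The same argument applies at all centers in $B_{r/2}$. But $J_u$ has density one at almost all of its points, so $x\notin K$. ∎

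By (b) and (H1), on each component of $X\setminus K$ either $u\equiv0$ or $|u|\ge\delta$. By (a), (c) and a covering argument,
$$|B_r\cap\{\operatorname{dist}(\cdot,K)<t\}|\le Crt\qquad(t\le r)\tag{2.1}$$
for small interior disks.

## 3. Blow-up limits

Let $u_k$ be almost minimizers in $X_k$ with the same constants. Let $r_k\to0$ and $\operatorname{dist}(x_k,\partial X_k)/r_k\to\infty$. Put
$$U_k(x)=u_k(x_k+r_kx),\qquad\varepsilon_k=\sqrt{r_k},\qquad G_k=\nabla U_k/\varepsilon_k .$$
Let $F_k$ be $F$ with the Dirichlet term multiplied by $\varepsilon_k^{-2}$. On every fixed disk, $U_k$ minimizes $F_k$ up to an error $o(1)$.

In Sections 3–5, $K$ denotes a limit set. After passing to a subsequence:

- the rescaled free boundaries converge locally in the Hausdorff sense to a closed set $K$;
- the measures $F_k(U_k;\cdot)$ converge weakly to $\mu$, and their surface parts to $\sigma$;
- $G_k\rightharpoonup G$ in $L^2_{\rm loc}$.

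Lemma 2.1 gives $\mu(B_r)\le Cr$ for all disks, and $\sigma(B_r(x))\ge cr$ for $x\in K$. Thus $K=\operatorname{spt}\sigma$ and
$$c\,\mathcal H^1\llcorner K\le\sigma\le\mu\llcorner K\le C\,\mathcal H^1\llcorner K.\tag{3.1}$$

Fix a point in each component $D$ of $\mathbb R^2\setminus K$, and let $a_k^D$ be the value of $U_k$ there. By Lemma 2.1(b), we may assume that $a_k^D\to a^D$ and
$$(U_k-a_k^D)/\varepsilon_k\to v\quad\text{locally uniformly and in }H^1_{\rm loc}(D).$$
Here $v$ is harmonic. Off $K$ we have $G=\nabla v$ and $\mu=|G|^2dx$. We may also assume that every sequence $(a_k^D-a_k^{D'})/\varepsilon_k$ converges in $\mathbb R^m\cup\{\infty\}$.

Call $D$ *material* if $a^D\ne0$, and *void* otherwise. On compact subsets of a void, $U_k=0$ for large $k$. Put $\theta_D=\theta(a^D)$, and let $\Theta$ be the function equal to $\theta_D$ on each $D$.

**Rescaling a limit.** Let $x\in\mathbb R^2$, and let $\rho_j\to0$ or $\rho_j\to\infty$. If $k(j)$ grows fast enough, then $U_{k(j)}(x+\rho_j\,\cdot)$ is again a blow-up sequence. Its limit objects are subsequential limits of
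$$(K-x)/\rho_j,\qquad\rho_j^{-1}\mu(x+\rho_j\cdot),\qquad\rho_j^{-1}\sigma(x+\rho_j\cdot),\qquad\rho_j^{1/2}G(x+\rho_j\cdot).$$
We can also make the error in the convergence to $v$ equal to $o(\sqrt{\rho_j})$ on any prescribed sequence of compact sets disjoint from $K$. Hence statements about all blow-up limits apply to their tangents and blow-downs.

**Lemma 3.1.**

*(a) Let $\varphi_k\in SBV(\mathbb R^2;\mathbb R^m)$ be supported in a fixed disk, with $J_{\varphi_k}\subset J_{U_k}$ up to null sets and $\|\varphi_k\|_\infty+\|\nabla\varphi_k\|_2\le C$. Then $\int G_k\cdot\nabla\varphi_k\to0$. In particular, $\operatorname{div}G=0$ in $\mathbb R^2$.*

*In (b) and (c), $O$ is a bounded piecewise smooth domain with $\mathcal H^1(K\cap\partial O)=0$.*

*(b) $\mu(O)\le\int_{\partial O}\Theta\,d\mathcal H^1$.*

*(c) Let $w_k$ be $SBV$ near $\overline O$, with $|w_k|\le2/\delta$. Suppose that $(w_k-U_k)/\varepsilon_k\to0$ in $H^1$ near each point of $\partial O\setminus K$. Then $\mu(O)\le\liminf F_k(w_k;O)$.*

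*Proof.* (a) The competitor $U_k+t\varepsilon_k\varphi_k$ increases the surface energy by at most $O(\varepsilon_k)$. Hence $2t\int G_k\cdot\nabla\varphi_k+Ct^2\ge-o(1)$ for every $t$.

(b) Compare with $U_k1_{\mathbb R^2\setminus O}$ and use dominated convergence on $\partial O$.

(c) Cover $K\cap\partial O$ by finitely many disks of total perimeter at most $\gamma$, with union $Z$. Choose $\chi\in C_c^\infty(O;[0,1])$ equal to $1$ outside a thin collar of $\partial O$. Take the collar so thin that the assumed convergence holds on its part outside $Z$. Comparison with $(\chi w_k+(1-\chi)U_k)1_{\mathbb R^2\setminus Z}$ proves the claim up to an error $C\gamma$. ∎

The next lemma shows that every point of $K$ is detected by jumps.

**Lemma 3.2.** *Let $B$ be an open disk meeting $K$.*

*(a) There are no constants $a_k$ such that $(U_k-a_k)/\varepsilon_k$ converges a.e. in $B$ to a function in $H^1(B)$.*

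*(b) There are uniformly bounded scalar functions $\beta_k\in SBV(B)$, with $J_{\beta_k}\subset J_{U_k}$ up to null sets, such that $\beta_k\to\beta\in SBV(B)$ a.e., $\nabla\beta_k\rightharpoonup\nabla\beta$ in $L^2$, and $\mathcal H^1(J_\beta)>0$.*

*Proof.* (a) Such a limit $h$ has gradient $G$, so it is harmonic. Apply Lemma 3.1(c) with $w_k=a_k+\varepsilon_kh$ on almost every smaller concentric disk $O$. This gives $\mu(O)\le\int_O|G|^2$. Thus $\mu(K\cap B)=0$, a contradiction.

(b) Take a component $D$ meeting $B$. Then $v_k=(U_k-a_k^D)/\varepsilon_k$ converges off $K$ to a function $\hat v$ with values in $\mathbb R^m\cup\{\infty\}$.

Let $b\in C^1(\mathbb R^m)$ be constant near infinity, with $|\nabla b|\le1$. By $SBV$ compactness, $\beta_k=b(v_k)$ and $\beta=b(\hat v)$ have all the required properties except perhaps the last. Also $|\nabla\beta|\le|G|$.

Suppose that every such $\beta$ lies in $H^1(B)$. Let $b$ increase to $(1+|\xi|^2)^{1/2}$. Since $\hat v$ is bounded on some disk, Poincaré's inequality shows that $\hat v$ is finite a.e. in $B$. Letting $b$ tend to the coordinate functions now gives $\hat v\in H^1(B)$. This contradicts (a). ∎

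## 4. The limit set has no bounded component

**Proposition 4.1.** *Every component of $K$ is unbounded.*

*Proof.* Otherwise $K$ has a nonempty compact, relatively open subset, by the Šura-Bura theorem. Take a component of a small smooth neighborhood of that subset and fill its holes. This gives a smooth Jordan domain $O$ with $K\cap O\ne\emptyset$ and $K\cap\partial O=\emptyset$.

Let $N$ be a thin tubular neighborhood of $\partial O$. It lies in one component $D$, and we write $a_k=a_k^D$. By Green's representation formula,
$$v=h_1+h_2\quad\text{in }N,$$
where $h_1$ is harmonic in $N\cup(\mathbb R^2\setminus O)$ and $h_2$ is harmonic in $N\cup O$. Since $\operatorname{div}G=0$, the flux through $\partial O$ vanishes. So we may take $h_1=O(|x|^{-1})$ at infinity. Define
$$G^{(1)}=\begin{cases}\nabla h_1&\text{outside }O,\\ G-\nabla h_2&\text{in }O,\end{cases}\qquad G^{(2)}=G-G^{(1)} .$$
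The field $G^{(1)}$ is divergence free, belongs to $L^2(\mathbb R^2)$, and is $O(|x|^{-2})$ at infinity. Its curl has compact support in $O$.

**Step 1: $h_1\not\equiv0$.** Otherwise $G^{(1)}$ has compact support in $O$, and so is orthogonal to $\nabla h_2$. Lemma 3.1(c) with $w_k=a_k+\varepsilon_kh_2$ gives
$$\mu(O)\le\int_O|\nabla h_2|^2\le\int_O|G|^2 .$$
This contradicts $\mu(K\cap O)>0$.

**Step 2: $K\not\subset O$.** Otherwise $h_2$ extends to an entire harmonic function with $\int_{B_R}|\nabla h_2|^2\le CR$ for large $R$. So $h_2$ is constant. Let $\chi_R$ be a standard cutoff, equal to $1$ on $B_{R/2}$ and supported in $B_R$. Lemma 3.1(c) with $w_k=a_k+\varepsilon_k(h_2+(1-\chi_R)h_1)$ gives $\mu(B_R)\le CR^{-2}$. This is impossible for large $R$.

**Step 3: the interaction energy is harmonic.** Write $f^y=f(\cdot-y)$ and put
$$\mathcal I(y)=\int_{\mathbb R^2}(G^{(1)})^y\cdot G^{(2)} .$$
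The integral converges and is continuous in $y$, because $\int_{B_R}|G^{(2)}|\le CR^{3/2}$ for large $R$. For a test function $\zeta$ supported near $0$,
$$\int\mathcal I\,\Delta\zeta=\int\Delta(\zeta*G^{(1)})\cdot G^{(2)}=\int\nabla^\perp(\zeta*\operatorname{curl}G^{(1)})\cdot G^{(2)}=0 .$$
The last equality holds because $G^{(2)}=\nabla h_2$ in $O$. Hence $\mathcal I$ is harmonic near $0$.

**Step 4: translation.** By Step 2, there is a disk $B$ meeting $K$ whose closure is disjoint from $\overline O$. We may take it disjoint from $N$. Let $\beta_k,\beta$ be given by Lemma 3.2(b), and let $\varphi\in C_c^\infty(B;\mathbb R^m)$.

Choose $\chi\in C_c^\infty(O\cup N;[0,1])$ with $\chi=1$ near $\overline O$. For small $y$ and large $R$, consider the competitor
$$w_k=\chi\big[U_k^y+\varepsilon_k(h_2-h_2^y)\big]+(1-\chi)\big[U_k+\varepsilon_k\chi_R(h_1^y-h_1)+t\varepsilon_k\varphi\beta_k\big].$$
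The jumps inside $O$ are translated, the other jumps stay in place, and all traces change by $O(\varepsilon_k)$. So the surface energy increases by at most $o(1)$.

Near $\operatorname{spt}\nabla\chi$, both brackets equal $a_k+\varepsilon_k(h_1^y+h_2)+o(\varepsilon_k)$ in $H^1$. The energy $|G_k|^2$ near $K$ appears, translated or not, on both sides of the comparison, and cancels. For $t=0$, letting $k\to\infty$ and then $R\to\infty$, the change of Dirichlet energy therefore tends to
$$\int\Big(|(G^{(1)})^y+G^{(2)}|^2-|G|^2\Big)=2\big(\mathcal I(y)-\mathcal I(0)\big).$$
For general $t$ we also use $\int G_k\cdot\nabla(\varphi\beta_k)\to0$, from Lemma 3.1(a). The result is
$$0\le2\big(\mathcal I(y)-\mathcal I(0)\big)+2t\int\nabla(h_1^y-h_1)\cdot\nabla(\varphi\beta)+Ct^2 .\tag{4.1}$$

Taking $t=0$ shows that the harmonic function $\mathcal I$ has a local minimum at $0$. Hence it is constant near $0$, and the coefficient of $t$ in (4.1) vanishes.

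Since $h_1^y-h_1$ is harmonic in $B$, integration by parts turns that coefficient into an integral over $J_\beta$. As $\varphi$ is arbitrary,
$$\partial_\nu(h_1^y-h_1)=0\qquad\mathcal H^1\text{-a.e. on }J_\beta .$$
Choose one point $x\in J_\beta$, with normal $\nu_0$, where this holds for a countable dense set of small $y$. Then $\partial_{\nu_0}h_1$ is constant near $x$. By analyticity and decay, it vanishes identically. So the harmonic function $h_1$ is affine, and therefore zero. This contradicts Step 1. ∎

## 5. Classification of the limits

**Theorem 5.1.** *In every blow-up limit, $G_k\to0$ strongly in $L^2_{\rm loc}$. If $K\ne\emptyset$, the material components are one half-plane or two disjoint half-planes, and $K$ is the union of their boundaries. If there are two, $D$ and $D'$, then $|a_k^D-a_k^{D'}|/\varepsilon_k\to\infty$.*

If $K=\emptyset$, then $G$ is harmonic and $\int_{B_R}|G|^2\le CR$. So $G=0$, and the convergence is strong. From now on assume $K\ne\emptyset$.

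Since $\mathcal H^1(K\cap B_R)\le CR$ and all components are unbounded, $K$ has finitely many components. Each is closed, connected and of locally finite length. Each is therefore rectifiable, and any two of its points are joined in it by a simple rectifiable arc.

By the density bounds, at almost every $x\in K$ the sets $(K-x)/\rho$ converge to a line as $\rho\to0$. At such a point $\Theta$ has nontangential limits $\Theta^\pm(x)$ from the two sides.

**Lemma 5.2.** $\sigma=(\Theta^++\Theta^-)\mathcal H^1\llcorner K$ *and* $\mu=|G|^2dx+\sigma$.

*Proof.* At almost every $x\in K$ we have $\rho^{-1}\int_{B_\rho(x)}|G|^2\to0$. Passing to a tangent at a typical point, we may assume that $K=\{x_2=0\}$ and $G=0$. Then $\sigma$ and $\mu$ are multiples $\bar\sigma\le\bar\mu$ of length on $K$. Lemma 3.1(b) on thin rectangles gives $\bar\mu\le\Theta^++\Theta^-$.

Let $a_k^\pm$ be the constants of the two half-planes. By Lemma 3.2(a), $|a_k^+-a_k^-|\ge c_0\varepsilon_k$ for some $c_0>0$ and all large $k$.

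On $[0,1]\times[-t,t]$ we have $\int|G_k|\le C\sqrt t$. So, outside a set of $x_1$ of measure $C\sqrt t/c_0$, the vertical slice satisfies
$$\int_{-t}^t|\partial_2U_k|\,dx_2\le c_0\varepsilon_k/2 .$$
Its end values are $a_k^\pm+o(\varepsilon_k)$, so it must jump. The upper trace at its highest jump is $a_k^++o(1)$, and the lower trace at its lowest jump is $a_k^-+o(1)$. Integrate over these slices, then let $k\to\infty$ and $t\to0$. This gives $\bar\sigma\ge\Theta^++\Theta^-$. ∎

**Lemma 5.3.** *Let $D$ be material, and let $W$ be a Jordan domain with rectifiable boundary contained in $K\cup D$. Then*
$$\theta_D^{-1}\int_W|G|^2+\operatorname{Per}(D\cap W)\le2\,\mathcal H^1(D\cap\partial W).\tag{5.1}$$

*Proof.* Let $\phi$ map $\{|\xi|>1\}$ conformally onto the exterior of $W$. As $\rho\downarrow1$, $\phi'(\rho e^{it})$ converges in $L^1$ and almost everywhere, and almost every radial image meets $\partial W$ normally [Po, §6.3].

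Lemma 3.1(b) applies to the interior of $\phi(\{|\xi|=\rho\})$ for all but countably many $\rho$. Passing to the limit gives
$$\mu(\overline W)\le\theta_D\mathcal H^1(D\cap\partial W)+\int_{K\cap\partial W}\Theta^{\rm out},$$
where $\Theta^{\rm out}$ is the limit from outside $W$.

At almost every point of $K\cap\partial^*(D\cap W)$, one side of $K$ has weight $\theta_D$ and is not an outer side of $W$. So Lemma 5.2 gives
$$\mu(\overline W)\ge\int_W|G|^2+\theta_D\mathcal H^1(K\cap\partial^*(D\cap W))+\int_{K\cap\partial W}\Theta^{\rm out}.$$
The rest of $\partial^*(D\cap W)$ lies in $D\cap\partial W$, and (5.1) follows. ∎

**Lemma 5.4.** *If $D$ contains an open half-disk whose diameter lies in $K$, then $G=0$ in $D$.*

*Proof.* We may assume that $D$ is material. Apply (5.1) to an isosceles triangle of height $t$ with a fixed base on the diameter. This gives $\int_W|G|^2\le Ct^2$. So the mean of $|G|$ over a strip of width $t/2$ along the middle half of the base tends to $0$.

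Consequently the holomorphic function $\partial_1v-i\partial_2v$, extended by zero across that segment, is weakly holomorphic. It therefore vanishes in $D$. ∎

*Proof of Theorem 5.1.* Since $\sigma\neq0$, there is a material component $D$.

**Step 1: the components of $\mathbb R^2\setminus D$ are convex.** Each such component $V$ contains a component of $K$. So there are finitely many, and they are unbounded. Both $V$ and its complement are connected. By unicoherence of the plane, $\partial V\subset K$ is connected.

Suppose that an open segment $(z_1,z_2)\subset D$ has both ends on $\partial V$. Close it by a simple arc in $K$ to obtain a Jordan domain $W$. Then (5.1) gives $\operatorname{Per}(D\cap W)\le2|z_1-z_2|$.

The segment lies in $\partial^*(D\cap W)$ and has a constant normal $\nu_0$. The integral of the normal over the whole reduced boundary is zero. So the rest of that boundary has normal $-\nu_0$ almost everywhere. Thus $1_{D\cap W}$ is invariant in the direction of the segment, which is absurd.

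It follows that $V\cap B$ is convex whenever the disk $B$ misses the other components. A closed, connected, locally convex set is convex, by the Tietze–Nakajima theorem.

**Step 2: every end of $D$ has opening at least $\pi$.** Let $V_1,\dots,V_q$ be these convex sets. Each has connected complement, so its boundary has two branches going to infinity, with limiting tangent directions. For a ray the two branches coincide. Outside a large disk, $D$ therefore consists of $q$ curvilinear sectors. Their limiting openings have sum at most $2\pi$.

Suppose that one opening is $\gamma<\pi$. Its two branches can be joined at radius $R$ by a crosscut of length $2R\sin(\gamma/2)+o(R)$. If $\gamma=0$, use a circular arc. Otherwise use two short circular arcs and a chord. Apply (5.1) to the part of the sector between a fixed circle and this crosscut. It gives $2R\le2R\sin(\gamma/2)+o(R)$, a contradiction. In particular, $q\le2$.

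If there is a second material component $D'$, it lies in some $V_j$. It too has an end of opening at least $\pi$, so $V_j$ is a half-plane. Then $q=1$, and $D$ is a half-plane. By symmetry so is $D'$, and there is no third material component.

In all cases, Lemma 5.2 and $K=\operatorname{spt}\sigma$ show that $K$ is the union of the boundaries of the material components.

**Step 3: blow-down.** By Step 2, $K/R$ converges as $R\to\infty$ to a finite union of rays. By Lemma 5.4, the field of any blow-down vanishes. By Lemma 5.2, its measures $\mu$ and $\sigma$ coincide. Hence
$$\int_{B_R}|G|^2=(\mu-\sigma)(B_R)=o(R).\tag{5.2}$$
Interior estimates then give $v=o(|x|^{1/2})$ in closed subsectors of every end.

Suppose that the material ends have total opening $2\pi$, and that $(a_k^D-a_k^{D'})/\varepsilon_k$ is bounded for all material $D,D'$. Then the blow-down sequence, normalized with a single constant, converges to $0$ almost everywhere. This contradicts Lemma 3.2(a).

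This excludes $q=2$, and excludes that $\mathbb R^2\setminus D$ is a ray. For two half-planes it proves $|a_k^D-a_k^{D'}|/\varepsilon_k\to\infty$, while $G=0$ by Lemma 5.4.

**Step 4: the remaining case.** Now $D$ is the only material component, and $V=\mathbb R^2\setminus D$ is convex and unbounded, with nonempty void interior. Place the origin in $V$.

Write $G=\nabla^\perp\psi$. The function $\psi$ is continuous by Morrey's lemma and harmonic in $D$. We normalize it to vanish on $V$. It then vanishes somewhere on each circle $\partial B_R$, so $\|\psi\|_2\le2R\|\partial_\tau\psi\|_2$ on that circle. As in Bonnet's argument [Bo], for almost every $R$,
$$\int_{B_R}|G|^2=\int_{\partial B_R}\psi\cdot\partial_r\psi\le R\int_{\partial B_R}|G|^2 .$$
Thus $R^{-1}\int_{B_R}|G|^2$ is nondecreasing. By (5.2), $G=0$.

A large circle $\partial B_R$ meets $\partial V$ in exactly two points $z_1,z_2$. Let $H$ be the half-plane bounded by the line through them that contains $D\cap\partial B_R$. Lemma 3.1(c) with $w_k=a_k^D1_H$ gives $\mathcal H^1(\partial V\cap B_R)\le|z_1-z_2|$. Hence $V$ is a half-plane.

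In every case $G=0$, so $\mu=\sigma$ by Lemma 5.2. This says that $G_k\to0$ strongly. ∎

## 6. Proof of Theorem 1

Here $K$ is again the free boundary of $u$. All centers lie in $B_d(x_0)$ and all radii are small. The compactness arguments allow $u$ to vary, so their constants are uniform. Put
$$M(x,r)^2=r^{s/2}+\sup\Big\{\frac1\rho\int_{B_\rho(y)}|\nabla u|^2:\ B_\rho(y)\subset B_r(x)\Big\}.$$
By Theorem 5.1, $M(x,r)\to0$ uniformly as $r\to0$.

**Step 1: chains of disks.** We claim that for each $y\in A$ and small $r$ there is a point $y_r$ with
$$B_{r/4}(y_r)\subset A\cap B_r(y),\qquad|u(y)-u(y_r)|\le CM(y,r)\sqrt r .\tag{6.1}$$
For $r<\operatorname{dist}(y,K)$, take $y_r=y$.

Suppose that $y_r$ is given. Theorem 5.1 and compactness provide a unit vector $n$ such that $A$ contains $B_{r/2}(y_r+\frac r2n)$ and all the disks $B_{r/8}(y_r+tn)$, $0\le t\le r/2$. Indeed, in the limit one takes the inner normal of the relevant half-plane. Set $y_{2r}=y_r+\frac r2n$. Lemma 2.1(b) gives $|u(y_{2r})-u(y_r)|\le CM(y,2r)\sqrt r$. Summing over dyadic radii proves (6.1).

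**Step 2: there are at most two phases.** For $y\in A\cap B_r(x)$, the points $y_r$ lie in $B_{2r}(x)$, at distance at least $r/4$ from $K$. By Theorem 5.1, for small $r$ they lie in at most two convex subsets of $B_{2r}(x)$ at distance at least $r/8$ from $K$. If there are two, the values of $u$ on them differ by an arbitrarily large multiple of $\sqrt r$.

Together with (6.1) and Lemma 2.1(b), this gives $r_1\le\delta^2/4$ such that the following holds for $r\le r_1$.

> **(P)** $A\cap B_r(x)$ is the union of at most two sets. On each, $\operatorname{osc}u\le CM(x,3r)\sqrt r\le\sqrt r$. Values on different sets differ by at least $3\sqrt r$.

Let $E_1,E_2$ be these sets for $B_{r_1}(x_0)$, where $E_2$ may be empty. They are unions of components of $B_{r_1}(x_0)\setminus K$. Each $1_{E_i}$ is a Lipschitz function of $u$, so $E_i$ has finite perimeter.

Let $y,z\in E_i\cap B_{r_1/4}(x_0)$. For $2|y-z|\le r\le r_1$, property (P) shows that $|u(y)-u(z)|/\sqrt r\notin(1,3)$. This ratio is at most $1$ when $r=r_1$, and hence for all such $r$ by continuity. Applying (P) at the smallest radius gives
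$$|u(y)-u(z)|\le CM(y,6|y-z|)\,|y-z|^{1/2}.\tag{6.2}$$
So near $x_0$, $u|_{E_i}$ extends continuously to a function $u_i$ on $\overline{E_i}$, and
$$F(u;B)=\sum_i\Big(\int_{E_i\cap B}|\nabla u|^2+\int_{\partial^*E_i\cap B}\theta(u_i)\Big).\tag{6.3}$$

**Step 3: energy decay.** We claim that, for a sufficiently small fixed $\tau$, all small $r$, and all $x\in B_{r_1/8}(x_0)$,
$$\frac1{\tau r}\int_{B_{\tau r}(x)}|\nabla u|^2\le\frac14M(x,r)^2 .\tag{6.4}$$

Consider a blow-up sequence with such centers. Write $M_k=M(x_k,r_k)$, and let $E^k$ be the rescaled set $E_i$. By Theorem 5.1, along a subsequence $1_{E^k}\to1_H$ almost everywhere, where $H$ is empty, a half-plane, or the plane. It cannot contain two material components, because of (6.2).

By (6.2), for suitable constants $c_k$ the functions $v_k=(U_k-c_k)/(M_k\varepsilon_k)$ are uniformly bounded on $E^k\cap B_{1/20}$. Also $\int_{E^k\cap B_1}|\nabla v_k|^2\le1$. Let $w$ be a subsequential limit on $H\cap B_{1/20}$.

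Compare $U_k$ with $U_k+tM_k\varepsilon_k\varphi_k1_{E^k}$, where $\varphi_k$ is as in Lemma 3.1(a) and supported in $B_{1/20}$. After division by $M_k^2$, the errors are $O(\varepsilon_k/M_k+r_k^s/M_k^2)=o(1)$. Hence
$$\int_{E^k}\nabla v_k\cdot\nabla\varphi_k\to0 .$$
Fixed test functions show that $w$ is harmonic, with Neumann condition on $\partial H$. So $|\nabla w|\le C$ on $H\cap B_{1/40}$.

Now take $\varphi_k=\chi^2(v_k-c)1_{E^k}$, with $\chi$ a cutoff between $B_\tau$ and $B_{2\tau}$. For a suitable constant $c$,
$$\limsup_k\int_{E^k\cap B_\tau}|\nabla v_k|^2\le\frac C{\tau^2}\int_{H\cap B_{2\tau}}|w-c|^2\le C\tau^2 .$$
Summing over $i$ proves (6.4).

Apply (6.4) to all disks contained in $B_{\tau r/2}(x)$. For $\tau$ small, this gives $M(x,\tau r/2)^2\le\frac12M(x,r)^2$ for $x\in B_{r_1/16}(x_0)$. Thus $M(x,r)\le Cr^\alpha$ for some $\alpha\in(0,s/4]$. By (6.2), $u_i$ is of class $C^{1/2+\alpha}$ near $x_0$.

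**Step 4: each phase almost minimizes perimeter.** Work in a smaller disk about $x_0$. Let $\tilde u_i$ be the Whitney extension of $u_i$. It is of class $C^{1/2+\alpha}$ and satisfies $\delta/2\le|\tilde u_i|\le1/\delta$. Outside $\overline{E_i}$ we have $|\nabla\tilde u_i|\le C\operatorname{dist}(\cdot,K)^{\alpha-1/2}$. By (2.1) and Step 3,
$$\int_{B_r}|\nabla\tilde u_i|^2\le Cr^{1+2\alpha}.$$
Since $\tilde u_i$ is continuous and $K$ has finite length, $\tilde u_i\in H^1$.

Fix a small disk $B_r(x)$, and write $P=\operatorname{Per}(\cdot\,;\overline B_r(x))$. Let $Z$ minimize $P$ among sets equal to $E_1$ outside the disk. The set $Z\setminus E_2$ is admissible for the same problem, and
$$P(E_2\setminus Z)+P(Z\setminus E_2)\le P(E_2)+P(Z).$$
Therefore $P(E_2\setminus Z)\le P(E_2)$.

Compare $u$ with $\tilde u_11_Z+\tilde u_21_{E_2\setminus Z}$. Use (6.3), and freeze the weights $\theta(\tilde u_i)$ at $x$, at a cost $O(r^{3/2})$. We obtain
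$$P(E_1)\le P(Z)+Cr^{1+2\alpha}.$$
The same argument applies to $E_2$.

By Tamanini's theorem [Ta], a planar set with this property agrees almost everywhere with an open set of class $C^{1,\alpha}$, with uniform local estimates. By (6.3), $K$ is the union of the boundaries of the two open sets so obtained. These sets are disjoint, so they miss $K$ and are exactly $E_1$ and $E_2$.

If both boundaries pass sufficiently close to $x_0$, disjointness forces their normals to be almost opposite. This gives the graph description on a disk of uniform radius. Finally, the two traces differ at every point of $K$, by (P) and (H1). Hence $K=J_u$. ∎

## 7. Proof of Theorem 2

### 7.1 The equations

Write $z=x+iy$. We treat two graphs; for one graph, take $\lambda=0$ below. Reflect the lower piece, so that both pieces are epigraphs
$$E_j=\{y>g_j(x)\},\qquad g_1=g_+,\quad g_2=-g_- .$$
The gap is $h=g_1+g_2\ge0$.

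On $E_j$, the function $u_j$ is harmonic, with $\partial_\nu u_j=-u_j$ for the outer normal $\nu$. By Schauder theory it is $C^{1,\alpha}$ up to the boundary. This proves $\nabla u\in L^\infty_{\rm loc}$.

Regard boundary values as functions of $x$, and put
$$\omega_j=\arctan g_j',\qquad\kappa_j=(\sin\omega_j)',\qquad p_j=1-\frac{(\partial_\tau u_j)^2+C_0}{u_j^2},\qquad p=p_1+p_2 .$$
Here $\kappa_j$ is the curvature, at first only a distribution.

Transport $u_j$ by a vertical deformation taking $g_j$ to $g_j+t\phi_j$. By the Rellich identity and the Robin condition, the first variation of the energy of this piece is
$$\int\Big(\sin\omega_j\,(u_j^2\phi_j)'+p_ju_j^2\phi_j\Big)dx=\langle u_j^2(p_j-\kappa_j),\phi_j\rangle .$$
All pairs with $\phi_1+\phi_2\ge0$ are admissible for $t>0$. On $\{h>0\}$ there is no constraint. Hence
$$u_1^2(p_1-\kappa_1)=u_2^2(p_2-\kappa_2)=\lambda,\tag{7.1}$$
where $\lambda$ is a nonnegative measure supported on $\{h=0\}$.

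The continuous function $S=\sin\omega_1+\sin\omega_2$ has the sign of $h'$, so it vanishes on $\{h=0\}$. On $\{h>0\}$ it satisfies $S'=p$. Hence $S$ is Lipschitz, and
$$S'=p1_{\{h>0\}},\qquad(u_1^{-2}+u_2^{-2})\lambda=p1_{\{h=0\}},\qquad|\kappa_j-p_j|\le|p| .\tag{7.2}$$
Thus $g_j\in C^{1,1}$, which completes part 1.

### 7.2 Unique continuation for $p$

Place the origin at a contact point, with horizontal tangent.

**Proposition 7.1.** *Either $p\equiv0$ near $0$, or $p(x)=(a+o(1))x^k$ for some $a\ne0$ and some integer $k\ge0$.*

*Proof.* Put
$$I(x)=\Big|\int_0^x|p|\Big|,\qquad J(x)=\Big|\int_0^xI\Big|\le|x|I(x).$$
We construct a holomorphic function whose boundary values equal $p$ up to errors controlled by $I$. In Steps 1 and 2 we work on one piece $E$, with boundary $\Gamma$, and omit its index from $u,g,\omega$.

**Step 1: regularity of the gradient.** Let $f=u_x-iu_y$. The Robin condition reads
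$$fe^{i\omega}=\partial_\tau u-iu\quad\text{on }\Gamma.\tag{7.3}$$
Map the unit disk conformally by $\phi$ onto a $C^{1,1}$ Jordan subdomain of $E$ that agrees with $E$ near $0$. By Kellogg's theorem $\phi$ is bi-Lipschitz, so $\operatorname{Im}\log\phi'$ is Lipschitz on the circle. By M. Riesz's theorem on conjugate functions, $\log\phi'$ has boundary values in $W^{1,b}$ for every $b<\infty$.

By (7.3), $i\xi\phi'(\xi)f(\phi(\xi))$ has imaginary part $-u|\phi'|$ on the circle near $\phi^{-1}(0)$. Applying Riesz's theorem again, locally, shows that $f\circ\phi$ has boundary values in every $W^{1,b}$ there.

Consequently, near $0$, $f\in C^\gamma(\overline E)$ for every $\gamma<1$. Also, the nontangential maximal function of $f'$ belongs to $L^2(\Gamma)$ locally.

**Step 2: a complex ODE.** Define
$$T=fe^{i\omega}+iu,\qquad\Pi(f,u,\omega)=1-\frac{T^2+C_0}{u^2}.$$
On $\Gamma$ we have $T=\partial_\tau u$ and $\Pi=p_j$. Differentiating along $\Gamma$ and using (7.2),
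$$\frac{du}{dz}=e^{-i\omega}T,\qquad\frac{d\omega}{dz}=e^{-i\omega}\Pi+O(|p|),\qquad\frac{dx}{dz}=e^{-i\omega}\cos\omega .$$
Drop the error term and regard this as a holomorphic ODE in $E$, with the given coefficient $f(z)$. Picard iteration gives, near $0$, a holomorphic solution $(\hat u,\hat\omega,\hat x)$ with value $(u(0),0,0)$ at the origin. It is $C^1$ up to $\Gamma$. Gronwall's inequality along $\Gamma$ yields
$$|\hat u-u|+|\hat\omega-\omega|\le CI(x),\qquad|\hat x-x|\le CJ(x).\tag{7.4}$$

Since $\hat x'(0)=1$, the map $\hat x$ extends to a local $C^1$ diffeomorphism with differential close to the identity. Fix a large constant $L$. By (7.4), for small $x$ and small $y\ge LJ(x)$, the point $\hat x^{-1}(x+iy)$ lies in a fixed upward nontangential cone with vertex $x+ig(x)$. Its distance from the vertex is at most $2y$.

**Step 3: adding the two sides.** The function
$$\Phi=\sum_{j=1}^2\Pi(f_j,\hat u_j,\hat\omega_j)\circ\hat x_j^{-1}$$
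is holomorphic near $0$ above the $C^2$ curve $y=LJ(x)$. It is Hölder continuous up to that curve. Step 1 and (7.4) give a function $V\in L^2$ such that, for every $\gamma<1$,
$$|\Phi(x+iLJ(x))-p(x)|\le CI(x)+\min\{V(x)J(x),\,C_\gamma J(x)^\gamma\}.$$

Straighten the curve by a conformal map fixing $0$. On the boundary this is a $C^1$ change of variable $x=x(t)$, with $x'(0)>0$. We obtain a holomorphic function $\Psi$ on an upper half-disk, Hölder continuous on its closure. The real function $q(t)=p(x(t))$ satisfies
$$|\Psi(t)-q(t)|\le V_1(t)\Big|\int_0^t|q|\Big|,\qquad V_1\in L^2,\tag{7.5}$$
and, choosing $\gamma$ close to $1$,
$$q=O(|t|^b)\ \Longrightarrow\ \Psi-q=O(|t|^{b+1})\qquad(b>-1).\tag{7.6}$$

**Step 4: finite order.** By Schwarz reflection,
$$\Psi(\xi)-\frac1\pi\int_{-\rho}^\rho\frac{\operatorname{Im}\Psi(t)}{t-\xi}\,dt$$
extends holomorphically across $0$.

Suppose, for an integer $k\ge0$, that $q=O(|t|^b)$ for all $b<k$. This is true for $k=0$. By (7.6), $\operatorname{Im}\Psi=O(|t|^b)$ for all $b<k+1$. Insert the expansion
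$$\frac1{t-\xi}=\sum_{l=0}^k\frac{\xi^l}{t^{l+1}}+\frac{\xi^{k+1}}{t^{k+1}(t-\xi)} .$$
The singularity at $t=\xi$ costs at most a logarithm, by Hölder continuity. So on the closed half-disk, $\Psi$ is a polynomial of degree at most $k$ plus $O(|\xi|^b)$, for every $b<k+1$.

By (7.6), $q$ has the same expansion. The hypothesis on $q$ forces the polynomial to be $at^k$. If $a\ne0$, we are done. Otherwise the hypothesis holds for $k+1$.

**Step 5: infinite order.** It remains to treat the case in which $q$ and $\Psi$ vanish to infinite order at $0$. Let $\|\cdot\|$ denote the norm of $L^2(-\rho,\rho)$. Cauchy's theorem for $(\xi^{-k}\Psi)^2$ on the half-disk gives
$$\|t^{-k}\operatorname{Re}\Psi\|^2\le\|t^{-k}\operatorname{Im}\Psi\|^2+C\rho^{1-2k}.$$
Since $q$ is real, this and (7.5) imply
$$\|t^{-k}q\|\le2\|t^{-k}(\Psi-q)\|+C\rho^{-k}\le2\sqrt\rho\,\|V_1\|\,\|t^{-k}q\|+C\rho^{-k}.$$
Choose $\rho$, independently of $k$, so that the first term on the right can be absorbed. Then $\|(\rho/t)^kq\|\le C$ for every $k$. Hence $q\equiv0$ on $(-\rho,\rho)$. ∎

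### 7.3 Branch points

If $p\equiv0$ near the contact point, then (7.2) gives $h\equiv0$ there. Otherwise, by Proposition 7.1, $p$ has a strict sign on each side of $0$.

If $p<0$ on $(0,\rho)$, then (7.2) shows that $h$ is nonincreasing there, so it vanishes. But then $\lambda<0$ there, which is impossible. The same holds on the left. So $k$ is even and $a>0$.

Now $S$ is nondecreasing and $S(0)=0$, so $h$ is monotone on each side of $0$. After shrinking the interval, on each side either $h\equiv0$ or $h>0$. In the second case, $S'=p$ and $S=(1+o(1))h'$ give $h=(c+o(1))x^{k+2}$, with $c>0$.

This applies at every contact point, so branch points cannot accumulate. Part 2 follows. Every point has a neighborhood meeting at most two cavities, which gives the last assertion of the theorem.

### 7.4 Analyticity

Near any other point of $K$, (7.1) gives either
$$\kappa_1=p_1\qquad\text{or}\qquad(u_1^2+u_2^2)\kappa_1=u_1^2p_1-u_2^2p_2 .$$
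Schauder estimates for the Robin problem bootstrap these equations to $C^\infty$ regularity. For analyticity we follow the method of [KNS].

Undo the reflection. Map an upper half-disk conformally onto the upper side by $\phi$, with $\phi(0)=0$ and $\phi'(0)=1$. Write $\log\phi'=\varrho+i\omega$. Pull back $u_1$ by $\phi$. In the two-sided case, pull back $u_2$ by $\phi(\xi)-2i\operatorname{Im}\xi$. Call the results $w_1,w_2$.

The functions $w_1,w_2,\omega,\varrho$ solve an analytic second-order elliptic system, whose principal part at $0$ consists of Laplacians. The boundary conditions are the Robin conditions, the curvature equation, and a Cauchy–Riemann equation. Their linearized principal parts at $0$ are
$$\partial_2w_j=0,\qquad\partial_1\omega=c_1\partial_1w_1+c_2\partial_1w_2,\qquad\partial_1\varrho=\partial_2\omega .$$
For a decaying exponential solution, these force $w_j$, then $\omega$, then $\varrho$ to vanish. So the complementing condition holds.

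By Morrey's theorem [Mo, §6.8], smooth solutions of analytic elliptic systems with analytic complementing boundary conditions are analytic up to the boundary. Hence $\phi$, and therefore the arc, is analytic. This completes the proof of Theorem 2. ∎

## 8. Two spectral applications

Let $\theta(\xi)=\beta|\xi|^2$, with $\beta>0$. Consider the following relaxed shape optimization problems.

**Sums of Robin eigenvalues.** Minimize $F(u;\mathbb R^2)$ among $u\in SBV(\mathbb R^2;\mathbb R^m)$ with $L^2$-orthonormal components and $|\{u\ne0\}|$ prescribed. This is the problem of minimizing $\lambda_1+\dots+\lambda_m$ at fixed area. Existence and the bounds (H1) are due to Nahon [Na].

**Optimal Robin partitions.** Minimize $F(u;\mathbb R^2)$ among $u$ vanishing outside a bounded Lipschitz domain $X$, with $u_i\ge0$, $\|u_i\|_2=1$, and $u_iu_j=0$ for $i\ne j$. Existence and (H1) are due to Bucur, Fragalà and Giacomini [BFG], who ask about the regularity of the free boundaries.

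**Corollary 3.** *Theorem 1 applies to these minimizers. In particular, inside $X$ the cells of an optimal planar Robin partition are locally bounded by $C^{1,\alpha}$ graphs, and no three cells meet at a point.*

*Proof.* We check (H2). We may assume that the competitor satisfies $F(w;\overline B_r)\le F(u;\overline B_r)$.

In the first problem, the Gram matrix and the area change by $O(r^2)$. A dilation by $1+O(r^2)$ and multiplication by a matrix $\mathrm{Id}+O(r^2)$ restore the constraints. They change $F$ by $O(r^2)$, which proves (H2).

In the second problem, normalizing the components in the same way proves (H2) for competitors with values on the nonnegative coordinate axes. In particular, $F(u;\overline B_r)\le Cr$.

For a general competitor $w$, set $\tilde w=w_ie_i$ where $w_i-\max_{j\ne i}|w_j|>t$, and $\tilde w=0$ where this holds for no $i$. For $t\in(\delta/4,\delta/2)$, we have $\tilde w=u$ outside $B_r$, $|\tilde w|\le|w|$, and $|\nabla\tilde w|\le|\nabla w|$. By the coarea formula, for some such $t$ the new jumps have length at most $C\int_{B_r}|\nabla w|\le Cr^{3/2}$. Thus (H2) holds with $s=1/2$. ∎
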